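# The rational dilation problem in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all compact sets $X\subset\mathbb C$ for which every contractive representation of $R(X)$ is completely contractive. We show that a spectral set need not be a complete $K$-spectral set for any $K$. We also solve the corresponding problem, at every matrix level, for constrained algebras on finite Riemann surfaces.

## 1. Introduction

Raghupathi [19] studied Nevanlinna–Pick interpolation for the algebras $\mathbb C+BH^\infty$, for algebras of finite codimension, and for multiply connected domains. He showed that the scalar interpolation criterion need not extend to matrices. The basic question about the relation between the scalar and matrix theories of such algebras is the rational dilation problem.

Let $X\subset\mathbb C$ be compact, and let $R(X)$ be the uniform closure of the rational functions with poles off $X$. The set $X$ is a *spectral set* for a Hilbert space operator $T$ if $\sigma(T)\subset X$ and $\|g(T)\|\le\|g\|_X$ for all such rational $g$. It is a *complete $K$-spectral set* if $\|F(T)\|\le K\|F\|_X$ for all matrices $F$ of such functions. By Arveson's theorem [3], the case $K=1$ holds exactly when $T$ has a normal $\partial X$-dilation.

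We say that *rational dilation holds on $X$* if every operator having $X$ as a spectral set has such a dilation. Equivalently, every contractive representation of $R(X)$ is completely contractive. Representations are always unital, and *$k$-contractive* means contractive on $k\times k$ matrices over the algebra.

### Previous results

See [4, 16] for surveys.

* Rational dilation holds on the disk (Sz.-Nagy), when $R(X)$ is a Dirichlet algebra (Berger, Foias, Lebow), and on annuli (Agler [1]).
* It fails on triply connected domains with analytic boundary (Agler–Harland–Raphael [2], Dritschel–McCullough [12]). With more holes, it fails when the Schottky double is hyperelliptic (Pickering [17]).
* A spectral set bounded by $n+1$ disjoint Jordan curves is a complete $(2n+1)$-spectral set (Douglas–Paulsen [10]).
* There are contractive representations that are not completely contractive for $\mathbb C+z^2A(\mathbb D)$ (Dritschel–Jury–McCullough [11]). The same holds for $\mathbb C+BA(\mathbb D)$, where $B$ is a finite Blaschke product of degree at least two, and for some related algebras (Dritschel–Undrakh [13]).

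To my knowledge, the problem was open even for a general smooth domain with three holes.

### New results

**Theorem A.** *For a compact set $X\subset\mathbb C$ the following are equivalent.*

1. *Rational dilation holds on $X$.*
2. *Every finite-dimensional contractive representation of $R(X)$ is completely contractive.*
3. *For each $x\in X$, the probability measures on $\partial X$ that represent $x$ on $R(X)$ form a point or a line segment.*
4. *All of the following hold:*
   * *(a) every point of $\partial X$ is a peak point for $R(X)$;*
   * *(b) every component of $\operatorname{int}X$ is simply or doubly connected;*
   * *(c) every function in $H^\infty(\operatorname{int}X)$ is a pointwise limit of a bounded sequence in $R(X)$.*

In particular, rational dilation fails, already for a finite matrix, whenever some component of $\operatorname{int}X$ has two or more holes. No symmetry, regularity or finite connectivity is required.

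**Theorem B.** *Suppose $a\in\partial X$ is not a peak point for $R(X)$. Then there is an operator $T$, with $T-aI$ compact, for which $X$ is a spectral set but not a complete $K$-spectral set for any $K$. Thus $T$ is not similar to any operator with a normal $\partial X$-dilation.*

Write $\Delta(a,r)$ for an open disk. An example is
$$X=\overline{\mathbb D}\setminus\bigcup_{j\ge1}\Delta(2^{-j},8^{-j}),\qquad a=0.$$
Here $dz/(2\pi iz)$ on the boundary circles is a finite measure that represents $0$ and has no atom, so $0$ is not a peak point. In Pisier's counterexample on the disk [18], the scalar constant is necessarily larger than $1$. In Theorem B it equals $1$.

**Theorem C.** *Let $R$ be a connected finite bordered Riemann surface. Let $A$ be a unital subalgebra of $A(R)$ defined by $q\ge0$ independent linear conditions on finitely many values and derivatives at interior points. Put $\beta=b_1(R)+2q$, where $b_1$ is the first Betti number. If $\beta\ge2$, then for every $k\ge1$ there is a finite-dimensional representation of $A$ that is $k$-contractive but not $(k+1)$-contractive.*

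If $\beta\le1$, then $A$ is the disk algebra or an annulus algebra, and contractive representations are completely contractive. So Theorem C is also a complete classification.

### Background used

We use the theorems of Sz.-Nagy and Agler, standard facts on uniform algebras [14], and the classical properties of the Szegő kernel listed in Section 4. We also use the following result. The *Gleason distance* on $X$ is
$$d(b,c)=\sup\{|g(b)-g(c)|:g\in R(X),\ \|g\|\le1\}.$$

**Browder's theorem** [7]. *If $c$ is not a peak point for $R(X)$, then for every $\eta>0$ the set $\{b\in X:d(b,c)<\eta\}$ has area density $1$ at $c$.*

## 2. Realizations

The following lemma is a form of Agler's separation argument, as used in [11, 12].

**Lemma 2.1.** *Let $A$ be a uniform algebra whose finite-dimensional $k$-contractive representations are all $N$-contractive. Let $\Sigma$ be a finite set of characters, let $a\in\Sigma$, and let $F\in M_N(A)$ satisfy $\|F\|<1$ and $F(a)=0$. Then on $\Sigma$,*
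$$F=C\Phi(I-D\Phi)^{-1}B,\tag{2.1}$$
*where $\begin{pmatrix}0&C\\B&D\end{pmatrix}$ is a finite unitary matrix and $\Phi=\bigoplus_i\Phi_i$, with $\Phi_i\in M_k(A)$, $\|\Phi_i\|<1$ and $\Phi_i(a)=0$.*

*Proof.* Let $\mathcal C$ be the convex cone of Hermitian kernels on $\Sigma$ generated by
$$H(w)^*\big(I-\Psi(w)^*\Psi(z)\big)H(z),$$
where $H:\Sigma\to M_{k,N}$, $\Psi\in M_k(A)$ and $\|\Psi\|<1$. Suppose $I-F(w)^*F(z)\notin\mathcal C$. Then some nonzero linear functional $\Lambda$ is nonnegative on $\mathcal C$ and nonpositive at this kernel.

Give the functions $\Sigma\to M_{1,N}$ the semi-inner product $\langle u,v\rangle=\Lambda(v(w)^*u(z))$. Modulo null vectors, multiplication defines a finite-dimensional $k$-contractive representation $\pi$. The constant rows generate this module, so $\Lambda(I)>0$. Since $\Lambda(F(w)^*F(z))\ge\Lambda(I)$, we get $\|\pi(F)\|\ge1$, a contradiction.

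Hence
$$I-F(w)^*F(z)=H(w)^*\big(I-\Phi(w)^*\Phi(z)\big)H(z)$$
for a finite direct sum $\Phi$. Applying a matrix Möbius map to each summand, and changing $H$ accordingly, we arrange that $\Phi(a)=0$. The map
$$(\xi,\Phi(z)H(z)\xi)\mapsto(F(z)\xi,H(z)\xi)$$
preserves inner products, so it extends to a unitary matrix. Its upper left corner is $F(a)=0$. Eliminating $H$ gives (2.1). ∎

Unitarity implies that $B$ and $C^*$ are isometries and that
$$B^*D=0,\qquad DC^*=0,\qquad DD^*D=D.\tag{2.2}$$
It also implies that the right side of (2.1) is contractive everywhere.

## 3. Non-peak boundary points

In this section $a\in\partial X$ is not a peak point.

**Lemma 3.1.** *For all $\eta,r,M>0$ there are $b,c\in X\cap\Delta(a,r)$ with $d(a,b),d(a,c)\le\eta$ and $d(b,c)>M|b-c|$.*

*Proof.* Suppose not. Decreasing $\eta$ and $r$, we may assume $Mr<\eta<1$. The set $E=\{b\in X:d(a,b)\le\eta\}$ is compact. Choose $p\notin X$ with $|p-a|<r/2$, and let $c$ be a point of $E$ nearest to $p$.

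Then $|c-a|<r$, so $d(a,c)\le M|c-a|<\eta$. A peak point has Gleason distance at least $1$ from every other point, so $c$ is not a peak point. By Browder's theorem, $E$ has density $1$ at $c$. This is impossible, because $\Delta(p,|p-c|)$ misses $E$. ∎

For $b\ne c$ put $D_{b,c}\,g=(g(b)-g(c))/d(b,c)$. This functional has norm $1$ on $R(X)$.

**Lemma 3.2.** *There is an absolute constant $C_1$ with the following property. For all $\eta,r>0$ there are distinct $b,c\in X$ and $g\in R(X)$ such that*
$$d(a,b),\ d(a,c),\ |D_{b,c}\,z|\le\eta,\qquad D_{b,c}\,g=1,$$
$$\|g\|\le C_1,\qquad g(a)=0,\qquad |g|\le\eta\ \text{ on }X\setminus\Delta(a,r).$$

*Proof.* We use Vitushkin's localization. For small $s>0$, take a smooth function $0\le\chi\le1$ supported in $\Delta(a,s)$, equal to $1$ on $\Delta(a,s/2)$, with $|\bar\partial\chi|\le4/s$.

Let $h$ be rational with $\|h\|_X<1$ and $h(a)=0$. Redefine $h$ to be zero outside a neighbourhood of $X$ on which $|h|<1$. Put
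$$k(z)=\frac1\pi\int\frac{h(\zeta)\,\bar\partial\chi(\zeta)}{z-\zeta}\,dA(\zeta),\qquad g_1=\chi h-k.$$
Then $g_1$ is holomorphic near $X$, so $g_1\in R(X)$. Uniformly in $h$, we have $|k|\le8$ everywhere, $|k|\le4s/(r-s)$ off $\Delta(a,r)$, and $k'=O(1/s)$ on $\Delta(a,s/4)$. Since $|h|\le d(a,\cdot)$ on $X$, Browder's theorem also gives
$$k(a)=O\Big(s^{-2}\int_{\Delta(a,s)}|h|\,dA\Big)\longrightarrow0\quad(s\to0),$$
uniformly in $h$. Fix $s$ so small that, for every such $h$, we have $|g_1|\le\eta/8$ at $a$ and off $\Delta(a,r)$.

By Lemma 3.1, choose $b,c\in X\cap\Delta(a,s/4)$ with $d(a,b),d(a,c)\le\eta$. Make $|b-c|/d(b,c)$ so small that $|D_{b,c}\,z|\le\eta$ and $|D_{b,c}\,k|\le1/12$ for every $h$. Finally choose $h$ with $|D_{b,c}\,h|\ge1/3$. Then $|D_{b,c}\,g_1|\ge1/4$, and $g=(g_1-g_1(a))/D_{b,c}\,g_1$ has the required properties. ∎

### Proof of Theorem B

We imitate Parrott's several-variable homomorphisms [15], using functionals that live at different scales near $a$.

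Fix $m$, and take anticommuting self-adjoint unitaries $\sigma_1,\dots,\sigma_m\in M_N$. They satisfy
$$\operatorname{tr}(\sigma_i\sigma_j)=N\delta_{ij},\qquad \Big\|\sum\lambda_i\sigma_i\Big\|\le\sqrt{2m}\,\|\lambda\|_\infty.$$
For $\lambda\in\mathbb C^m$ write $[\lambda_i]=\bigoplus_i\lambda_iI_N$. Let $P_0$ be the $m\times m$ block matrix whose first row is $(\sigma_1,\dots,\sigma_m)/(4\sqrt m)$. Let $Q_0$ have every block of its first column equal to $I_N$. All other blocks of $P_0$ and $Q_0$ are zero. Then $P_0[\lambda_i]Q_0$ has upper left block $\sum\lambda_i\sigma_i/(4\sqrt m)$, and its other blocks vanish. Choose invertible $P,Q$ so close to $P_0,Q_0$ that
$$\|P[\lambda_i]Q-P_0[\lambda_i]Q_0\|\le\frac{\|\lambda\|_\infty}{10m}.\tag{3.1}$$
In particular $\|P[\lambda_i]Q\|\le\frac12\|\lambda\|_\infty$.

With $P$ and $Q$ fixed, take $\eta\le1/m$ small. Apply Lemma 3.2 successively, with radii $r_1>\dots>r_m$, to obtain $b_i,c_i,g_i$ and $D_i=D_{b_i,c_i}$. Since $g_i(a)=0$, we may choose $r_{i+1}$ so that $|g_i|\le\eta$ on $X\cap\Delta(a,r_{i+1})$. At each point at most one $|g_i|$ exceeds $\eta$, so
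$$\sum_i|g_i|\le C_1+1.$$

Define
$$\pi_m(g)=\begin{pmatrix}P[g(b_i)]P^{-1}&P[D_ig]Q\\0&Q^{-1}[g(c_i)]Q\end{pmatrix}.$$
This is a representation, because $D_i(gh)=g(b_i)D_ih+(D_ig)h(c_i)$.

If $\|g\|\le1$ and $g(a)=0$, then $|g(b_i)|,|g(c_i)|\le\eta$. Hence $\|\pi_m(g)\|\le1$ once $\eta$ is small. Every element of the open unit ball of $R(X)$ is a disk automorphism composed with such a $g$. By von Neumann's inequality, $\pi_m$ is contractive. For small $\eta$ we also have $\|\pi_m(z)-aI\|\le1/m$.

Let $F=\sum_jg_j\bar\sigma_j$, where the bar denotes entrywise conjugation. Then $\|F\|\le C_1+1$. The unit vector $\xi=N^{-1/2}\sum_l e_l\otimes e_l$ satisfies $\langle(\bar\sigma_j\otimes\sigma_i)\xi,\xi\rangle=\delta_{ij}$. Looking at the upper right corner and using (3.1), we get
$$\|\pi_m(F)\|\ge\frac1{4\sqrt m}\Big\|\sum_{i,j}(D_ig_j)\,\bar\sigma_j\otimes\sigma_i\Big\|-\frac{C_1}{10}\ge\frac{\sqrt m}4-\frac{C_1}{10}.$$
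Thus $\|\pi_m\|_{cb}\to\infty$, and $T=\bigoplus_m\pi_m(z)$ proves the theorem. ∎

**Corollary 3.3.** *Each of conditions (2) and (3) of Theorem A implies (4a).*

*Proof.* For (2), use the representations $\pi_m$.

Suppose (3) holds and $a\in\partial X$ is not a peak point. The representing measures for $a$ on $\partial X$ are then all dominated by one finite measure $\omega$. Take $b,c,g$ from Lemma 3.2 and let $\eta,r\to0$. Then
$$\int|g|\,d\omega\le\eta\|\omega\|+C_1\,\omega(\Delta(a,r)\setminus\{a\})\to0.$$
By the Hahn–Banach theorem [14, Ch. II], the infimum of $\operatorname{Re}h(a)$ over $h\in R(X)$ with $\operatorname{Re}h\ge|g|$ on $\partial X$ equals the largest integral of $|g|$ against a representing measure. So we can choose such $h$ with $h(a)\to0$. Then $\|ge^{-h}\|\le1/e$ and $\|e^{-h}\|\le1$. But
$$D_{b,c}(ge^{-h})=e^{-h(c)}+g(b)D_{b,c}(e^{-h})\to1,$$
which contradicts $\|D_{b,c}\|=1$. ∎

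## 4. An obstruction from the Szegő kernel

### 4.1. Estimates independent of connectivity

Let $\Omega$ be a bounded domain whose boundary consists of finitely many disjoint analytic Jordan curves. Define $H^2(\Omega)$ using $ds/2\pi$. Let $S_c=S(\cdot,c)$ and $L_c=L(\cdot,c)$ be the Szegő and Garabedian kernels. The following facts are classical [6].

* The functions $S_c$ and $L_c-(z-c)^{-1}$ are holomorphic on $\overline\Omega$, and the latter vanishes at $c$.
* $L(z,c)=-L(c,z)$, and $L_c$ has no zeros on $\overline\Omega$.
* With $\theta=dz/(i\,ds)$,
$$\overline{S_c}=\theta L_c,\qquad\overline{L_c}=\theta S_c\qquad\text{on }\partial\Omega.\tag{4.1}$$
* The Ahlfors function $f_c=S_c/L_c$ maps $\Omega$ to $\mathbb D$. Its derivative $f_c'(c)=S(c,c)$ is maximal among holomorphic maps $\Omega\to\mathbb D$.

The Schwarz lemma, and Cauchy's formula applied to $L_c^2$, give
$$S(c,c)\le\frac1{\operatorname{dist}(c,\partial\Omega)},\qquad\Big|L(z,c)^2-\frac1{(z-c)^2}\Big|\le\frac{S(c,c)}{\operatorname{dist}(z,\partial\Omega)}.\tag{4.2}$$

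**Lemma 4.1.** *If $x_1,\dots,x_p\in\Omega$ are distinct and all $\alpha_i\ne0$, then $W=\sum_i(\alpha_iL_{x_i}+\bar\alpha_iS_{x_i})$ has at most $p-1$ zeros in $\Omega$.*

*Proof.* By (4.1), $\theta W^2\ge0$ on $\partial\Omega$. Suppose there are $m$ boundary curves. The winding number of $\theta$ is $\pm1$ on each curve, and the total is $2-m$. The function $W$ must vanish on every curve, since otherwise $W^2$ would have odd winding number there.

Let $Z$ and $Z_\partial\ge m$ count the interior and boundary zeros of $W$. The argument principle for $W^2$, with boundary zeros given half weight, yields $2(Z-p)+Z_\partial=m-2$. Hence $Z\le p-1$. ∎

Now fix a component $U$ of $\operatorname{int}X$ and a point $a\in U$. Choose bounded open sets $O_n\downarrow X$ with $\overline{O_{n+1}}\subset O_n$, each bounded by finitely many disjoint analytic curves. Let $\Omega_n$ be the component of $O_n$ containing $U$. A function holomorphic on $\Omega_n$, extended by zero to the rest of $O_n$, belongs to $R(X)$ by Runge's theorem.

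By (4.2), we may pass to a subsequence along which the kernels $S(z,w)$ and $(z-w)L(z,w)$ of $\Omega_n$ converge locally uniformly on $U\times U$. By Hurwitz's theorem, each limiting $L_c$ has no zeros. Both at level $n$ and in the limit, write
$$f=S_a/L_a,\qquad\gamma=S(a,a)=f'(a),\qquad K(z,w)=\big(1-f(z)\overline{f(w)}\big)S(z,w).$$
We suppress the index $n$ when the meaning is clear. We have $\gamma\ge1/\operatorname{diam}O_1$. At level $n$, $K$ is the reproducing kernel of $H^2\ominus fH^2$. The limit $K$ is therefore positive semidefinite.

**Lemma 4.2.** *For each $c\in U$, the function $L_c/L_a$ is bounded on $\partial\Omega_n$, uniformly in $n$.*

*Proof.* Fix $y\in U\setminus\{a,c\}$ and a connected open set $V\Subset U\setminus\{y\}$ containing $a$ and $c$. Work at level $n$, and let $x\in\Omega_n\setminus X$. Put
$$W_x=\alpha L_x+\bar\alpha S_x,\qquad W_y=L_y+S_y,$$
where $|\alpha|=1$ and $\bar\alpha^2f_x(c)\ge0$. Then $|L_x(c)|\le|W_x(c)|$ and $|W_x(a)|\le2|L_x(a)|$.

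Choose $s>0$ so that $h=sW_x/W_y$ satisfies $|h(a)|=1$. By Lemma 4.1, $h$ is holomorphic and zero-free on $V$ and takes the value $1$ at most once. On any disk in $V$, one of the two square roots of $h$ therefore omits $0$ and $1$. By Montel's theorem, the functions $h$ form a normal family. Hence $|h(c)|$ is bounded independently of $n$ and $x$.

The functions $W_y$ converge to a function that is zero-free, again by Hurwitz's theorem. It follows that
$$\Big|\frac{L_c(x)}{L_a(x)}\Big|=\Big|\frac{L_x(c)}{L_x(a)}\Big|\le2|h(c)|\,\Big|\frac{W_y(c)}{W_y(a)}\Big|$$
is uniformly bounded. Now let $x\to\partial\Omega_n$. ∎

### 4.2. The obstruction

**Proposition 4.3.** *Suppose the limit kernel $K$ has rank at least $3$. Then $R(X)$ has a finite-dimensional contractive representation that is not $2$-contractive. Moreover, the set of representing measures for $a$ on $\partial X$ has dimension at least $2$.*

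We will find two independent directions in which the Ahlfors function can be deformed. Deforming in both at once, with anticommuting coefficients, will violate an inequality satisfied by all functions (2.1) with $k=1$.

*Proof.* Choose $\Gamma=\{a,c_1,c_2\}\subset U$ such that the limit matrix $(K(c,c'))_{c,c'\in\Gamma}$ is positive definite. Implied constants below are independent of $n$, of $\varepsilon$, and of the functions being estimated.

**Step 1: two real functions.** Work at level $n$. Let $A_n^0$ denote the functions holomorphic on $\overline{\Omega_n}$ that vanish at $a$. Define a probability measure on $\partial\Omega_n$ by $d\mu=|S_a|^2ds/(2\pi\gamma)$. For $c\in\Gamma$ put
$$q_c=L_c/L_a,\qquad p_c=S_c/L_a,\qquad y_c=q_c-f(c)\overline{p_c}.$$
We regard $y_c$ as a function on $\partial\Omega_n$. Note that $y_a=q_a=1$ and $p_c\in A_n^0$. For $c\ne a$, the function $q_c$ vanishes at $a$, and its only pole is a simple one at $c$.

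On the boundary, $p_c=f\overline{q_c}$ by (4.1). By Lemma 4.2, $q_c$, $p_c$ and $y_c$ are all $O(1)$ there. Moreover,
$$fy_c=(f-f(c))q_c\in A_n^0,\qquad f\overline{y_c}=(1-\overline{f(c)}f)p_c\in A_n^0.$$
Since $S_a\overline{y_c}=K(\cdot,c)$, we have $\int y_c\overline{y_{c'}}\,d\mu=K(c,c')/\gamma$.

Pass to a subsequence along which the Gram matrices of the five real functions $1,\operatorname{Re}y_{c_i},\operatorname{Im}y_{c_i}$ converge. The limit has rank at least $3$. So there are constants $\alpha_{jc}$, independent of $n$, such that the functions
$$u_j=\operatorname{Re}\sum_{c\in\Gamma}\alpha_{jc}y_c\qquad(j=1,2)$$
satisfy
$$u_j=O(1),\qquad fu_j\in A_n^0,\qquad\int u_j\,d\mu\to0,\qquad\int u_ju_l\,d\mu\to\delta_{jl}.\tag{4.3}$$

**Step 2: a scalar inequality.** For a scalar or matrix function $h$ holomorphic on $U$ with $h(a)=0$, define
$$E_c(h)=\frac{(L_ah)(c)}\gamma,\qquad\ell_j(h)=\operatorname{Im}\sum_{c\in\Gamma}\alpha_{jc}E_c(h).$$
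Here $\operatorname{Im}M=(M-M^*)/2i$, and $E_a(h)=h'(a)/\gamma$. The level-$n$ functionals converge to the limiting ones, uniformly on bounded sets of functions.

Let $h\in A_n^0$ and $\psi=\bar fh$. By (4.1), the residue theorem and the reproducing property,
$$\int\psi q_c\,d\mu=\frac1{2\pi i\gamma}\int hL_aL_c\,dz=E_c(h),\qquad\int\psi p_c\,d\mu=\frac{\langle hS_c,S_a\rangle}\gamma=0.\tag{4.4}$$
The second identity gives $\int\psi\overline{p_c}\,d\mu=2\int(\operatorname{Re}\psi)\overline{p_c}\,d\mu$. Consequently
$$E_c(h)=i\int(\operatorname{Im}\psi)\,y_c\,d\mu+O\Big(\int|\operatorname{Re}\psi|\,d\mu\Big),$$
and so
$$\ell_j(h)=\int(\operatorname{Im}\psi)\,u_j\,d\mu+O\Big(\int|\operatorname{Re}\psi|\,d\mu\Big).\tag{4.5}$$
Taking $h=if$ shows that $\ell_j(if)=0$ in the limit.

Let $\varphi$ be rational with $\|\varphi\|_X<1$ and $\varphi(a)=0$. Put $\delta=1-\operatorname{Re}\varphi'(a)/\gamma$. For large $n$ we have $|\varphi|\le1$ on $\overline{\Omega_n}$. Then $\psi=\bar f\varphi-1$ satisfies
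$$|\psi|^2\le-2\operatorname{Re}\psi,\qquad\int|\operatorname{Re}\psi|\,d\mu=\delta.$$
Apply (4.3)–(4.5) and the Cauchy–Schwarz inequality, and let $n\to\infty$. For the limiting objects we obtain
$$E_c(\varphi-f)=O(\sqrt\delta),\qquad\Big(\sum_{j=1}^2\ell_j(\varphi-f)^2\Big)^{1/2}\le\sqrt{2\delta}+O(\delta).\tag{4.6}$$
By continuity, (4.6) holds for every $\varphi$ in the unit ball of $R(X)$ with $\varphi(a)=0$.

**Step 3: a matrix inequality.** In this step we use the limiting objects. Let $\sigma_1,\sigma_2\in M_2$ be anticommuting self-adjoint unitaries. For $M_2$-valued $F$ with $F(a)=0$, put
$$t(F)=2-\operatorname{Re}\operatorname{tr}F'(a)/\gamma,\qquad J(F)=\sum_{j=1}^2\operatorname{tr}\big(\sigma_j\,\ell_j(F-fI)\big).$$
We claim that every function of the form (2.1) with $k=1$ and $N=2$ satisfies
$$J(F)\le2\sqrt{t(F)}+O(t(F)).\tag{4.7}$$

Write $\Phi=\operatorname{diag}(\varphi_l)$. Absorbing phases into $C$ and $D$, we may assume $\varphi_l'(a)=(1-\delta_l)\gamma$ with $0\le\delta_l\le1$. Write the $l$-th rows of $B$ and $C^*$ as $m_l+e_l$ and $m_l-e_l$. Both matrices are isometries, so $\sum_l(|m_l|^2+|e_l|^2)=2$. Since $F'(a)=C\Phi'(a)B$,
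$$t:=t(F)=\sum_l\big(\delta_l|m_l|^2+(2-\delta_l)|e_l|^2\big).\tag{4.8}$$
In particular $\|B-C^*\|=O(\sqrt t)$.

For $c=c_1,c_2$, equations (2.2), (4.6) and (4.8) give
$$D\Phi(c)B=D\big(\Phi(c)-f(c)I\big)B+f(c)D(B-C^*)=O(\sqrt t).$$
In the same way, $C\Phi(c)D=O(\sqrt t)$. By (2.2),
$$F-C\Phi B=(C\Phi D)\big[D^*+\Phi(I-D\Phi)^{-1}\big](D\Phi B).$$
The Schwarz–Pick lemma on $U$ keeps $\|\Phi(c)\|$ uniformly below $1$. Therefore $E_c(F)=E_c(C\Phi B)+O(t)$. For $c=a$ this holds with no error term.

Next,
$$C\Phi B-fI=\sum_l(\varphi_l-f)(m_l-e_l)^*(m_l+e_l)+f\,(CB-I).$$
The Hermitian part of $CB-I$ is $-\frac12(B-C^*)^*(B-C^*)=O(t)$. Its skew-Hermitian part contributes nothing to $\ell_j$, because $\ell_j(if)=0$. By (4.6) and (4.8), the terms containing $e_l$ contribute
$$O\Big(\sum_l\big(\sqrt{\delta_l}\,|m_l||e_l|+|e_l|^2\big)\Big)=O(t).$$
Thus
$$\ell_j(F-fI)=\sum_l\ell_j(\varphi_l-f)\,m_l^*m_l+O(t).$$
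For real $x_1,x_2$ we have $\|x_1\sigma_1+x_2\sigma_2\|=(x_1^2+x_2^2)^{1/2}$. So (4.6), (4.8) and the Cauchy–Schwarz inequality yield
$$J(F)\le\sum_l\sqrt{2\delta_l}\,|m_l|^2+O(t)\le2\sqrt t+O(t).$$
This proves the claim.

Suppose now that every finite-dimensional contractive representation of $R(X)$ is $2$-contractive. Apply Lemma 2.1 on increasing finite sets whose union is dense in $U$, and use Vitali's theorem. It follows that (4.7) holds for every $F\in M_2(R(X))$ with $\|F\|<1$ and $F(a)=0$.

**Step 4: violating the inequality.** At level $n$ we first construct $h_j\in A_n^0$ with
$$h_j=O(1),\qquad\operatorname{Re}(\bar fh_j)=u_j^2\quad\text{on }\partial\Omega_n.\tag{4.9}$$
Put $g_j=fu_j\in A_n^0$ and $\lambda_{jc}=\alpha_{jc}g_j(c)$, and let
$$r_j=\sum_{c\in\Gamma}\big(\alpha_{jc}q_c-\overline{\alpha_{jc}f(c)}\,p_c\big).$$
Then $\operatorname{Re}r_j=u_j$ on the boundary. Define
$$h_j=r_jg_j-\sum_c\lambda_{jc}q_c+\sum_c\overline{\lambda_{jc}}\,fp_c.$$
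The poles at $c_1,c_2$ cancel, and $h_j(a)=0$ because $\lambda_{ja}=0$. Since $\bar fq_c=\overline{p_c}$, the contributions of the two sums to $\operatorname{Re}(\bar fh_j)$ cancel. This proves (4.9).

For small $\varepsilon>0$ set
$$F_0=fI+i\varepsilon(g_1\sigma_1+g_2\sigma_2)-\tfrac12\varepsilon^2(h_1+h_2)I.$$
On the boundary, $(u_1\sigma_1+u_2\sigma_2)^2=(u_1^2+u_2^2)I$. Together with (4.9), this gives $F_0^*F_0=I+O(\varepsilon^3)$ there. Dividing $F_0$ by a suitable number $1+O(\varepsilon^3)$, we obtain $F\in M_2(R(X))$ with $\|F\|<1$ and $F(a)=0$.

By (4.3)–(4.5), as $n\to\infty$,
$$J(F)=4\varepsilon+O(\varepsilon^2)+o(1),\qquad t(F)=2\varepsilon^2+O(\varepsilon^3)+o(1).$$
Then (4.7) gives $4\varepsilon\le2\sqrt2\,\varepsilon+O(\varepsilon^2)$, which is false for small $\varepsilon$. This proves the first assertion.

**Step 5: representing measures.** Pass to weak-star limits $\mu_\infty$ of $\mu$ and $\nu_j$ of $u_j\mu$. These measures live on $\partial X$, and $|\nu_j|\le O(1)\mu_\infty$. For $\varphi\in A_n^0$, equation (4.4) gives
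$$\int\varphi\,d\mu=E_a(\varphi f)=0,\qquad\int\varphi u_j\,d\mu=E_a(\varphi g_j)=0.$$
Hence $\mu_\infty+s_1\nu_1+s_2\nu_2$ is a representing measure for $a$ whenever $s_1,s_2$ are small real numbers.

Suppose $s_1\nu_1+s_2\nu_2=0$. Put $u=s_1u_1+s_2u_2$ and $g=fu\in A_n^0$. For $z\in U\setminus\{a\}$, the residue theorem gives
$$\frac{(z-a)g(z)L_a(z)^2}\gamma=\int\frac{\zeta-a}{\zeta-z}\,u(\zeta)\,d\mu(\zeta)\to0.$$
So $g\to0$ boundedly on $U$. By (4.3) and (4.5), $s_j=\lim\ell_j(ig)=0$. Thus $\nu_1$ and $\nu_2$ are linearly independent. ∎

## 5. Proof of Theorem A

In the three lemmas of this section we assume (4a). Write $G=\operatorname{int}X$ and $A=R(X)$. Here $S$, $K$ and $f$ denote the limiting objects on $U$, and $f_n$ is the Ahlfors function of $\Omega_n$, extended by zero to $O_n$.

**Lemma 5.1.** *If $K$ has rank at most $2$, then $f:U\to\mathbb D$ is proper of degree at most $2$ and has finitely many critical points. Moreover, $U$ is simply or doubly connected.*

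*Proof.* There is a nowhere zero row function $v:U\to\mathbb C^2$ with
$$S(z,w)=\frac{v(z)v(w)^*}{1-f(z)\overline{f(w)}}.\tag{5.1}$$
Let $\mathcal H$ be the Hilbert space with kernel $S$. Every $g$ in the unit ball of $A$ is a contractive multiplier of $\mathcal H$, because positivity of $(1-g(z)\overline{g(w)})S(z,w)$ passes to limits.

If $f$ is not proper, there are $z_j\to p\in\partial U$ with $f(z_j)$ converging in $\mathbb D$. We may assume that $v(z_j)/|v(z_j)|$ converges. By (5.1), the vectors $S_{z_j}/\|S_{z_j}\|$ then converge in norm to a unit vector $\xi$. If $g\in A$ peaks at $p$, it follows that $M_g^*\xi=\xi$. But $|g|<1$ on $U$, so the powers of $M_g^*$ tend strongly to $0$. This contradiction shows that $f$ is proper.

The kernel functions at distinct points are linearly independent, since they are eigenvectors of $M_z^*$ for distinct eigenvalues. By (5.1), those belonging to one fibre of $f$ span at most two dimensions. Hence $\deg f\le2$.

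If $|w|=r$ contains no critical value, each component of $f^{-1}(r\mathbb D)$ is planar and has at most two boundary curves. By the Riemann–Hurwitz formula, $f^{-1}(r\mathbb D)$ contains at most two critical points. Thus $f$ is an unbranched covering over some annulus $r_0<|w|<1$, and $U$ has at most two ends. ∎

**Lemma 5.2.** *If $K$ has rank at most $2$, then every $g\in H^\infty(U)$, extended by zero, is a pointwise limit on $G$ of a bounded sequence in $A$.*

*Proof.* For small $\delta>0$, the set $Y_\delta=\{\zeta\in U:\delta\le1-|f(\zeta)|\le2\delta\}$ is compact. Choose a smooth function $0\le\chi\le1$ on $U$ that equals $1$ where $|f|\le1-2\delta$, equals $0$ where $|f|\ge1-\delta$, and satisfies $\bar\partial\chi=O(|f'|/\delta)$. Extend it by zero. Choose $n$ with $|f_n-f|\le\delta$ on $Y_\delta$. For $z\in O_n$ put
$$g_\delta(z)=\chi(z)g(z)-\frac1\pi\int_{Y_\delta}\frac{g(\zeta)\,\bar\partial\chi(\zeta)}{z-\zeta}\left(\frac{1-\overline{f(\zeta)}f_n(\zeta)}{1-\overline{f(\zeta)}f_n(z)}\right)^2dA(\zeta).$$
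The squared factor is holomorphic in $z$ and equals $1$ at $z=\zeta$. Hence $\bar\partial g_\delta=0$ on $O_n$, and $g_\delta\in A$. With $w=f_n(z)$, the integral term is $O(\|g\|_\infty I(z))$, where
$$I(z)=\int_{Y_\delta}\frac{\delta\,|f'(\zeta)|}{|z-\zeta|\,|1-\overline{f(\zeta)}w|^2}\,dA(\zeta).$$

Put $\kappa(\zeta)=\operatorname{dist}(\zeta,\partial U)$. For $\zeta\in Y_\delta$, the map $f$ has a univalent inverse branch on $\Delta(f(\zeta),\delta)$. Koebe's theorem and the Schwarz–Pick lemma give
$$\delta/4\le\kappa(\zeta)|f'(\zeta)|\le4\delta.\tag{5.2}$$
Since $\deg f\le2$, we also have, uniformly for $|w|\le1$,
$$\int_{Y_\delta}\frac{|f'|^2\,dA}{|1-\bar fw|^2}\le2\int_{\delta\le1-|\lambda|\le2\delta}\frac{dA(\lambda)}{|1-\bar\lambda w|^2}=O(1).\tag{5.3}$$

By (5.2) and (5.3), the region $|z-\zeta|\ge\kappa(\zeta)/2$ contributes $O(1)$ to $I(z)$. On the remaining region we have $z\in U$ and $|z-\zeta|<\kappa(z)\le\frac32\kappa(\zeta)$. There the integrand is at most $6/(\kappa(z)|z-\zeta|)$, so the contribution is at most $12\pi$. Thus the functions $g_\delta$ are uniformly bounded.

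For fixed $z\in G$, equations (5.2) and (5.3) also give
$$I(z)=O\Big(\frac{\max_{Y_\delta}\kappa}{\operatorname{dist}(z,Y_\delta)}\Big)\to0\qquad(\delta\to0).$$
Hence $g_\delta\to g$ pointwise on $G$. ∎

The next lemma is a simple case of the structure theory of Davie [9] and Cole–Gamelin [8]. We include a proof. Regard $A^{**}=A^{\perp\perp}$ as a subalgebra of the commutative von Neumann algebra $C(X)^{**}$. Evaluation at the points of $G$ defines a contractive homomorphism $\rho:A^{**}\to H^\infty(G)$.

**Lemma 5.3.** *Suppose that, for every component $U$ of $G$, the range of $\rho$ contains $H^\infty(U)$, extended by zero. Then there are orthogonal projections $e,e_U\in A^{**}$ with sum $1$ such that $eA^{**}=eC(X)^{**}$ and $\rho$ maps $e_UA^{**}$ isometrically onto $H^\infty(U)$. Under this identification, bounded pointwise convergence on $U$ implies weak-star convergence. Also, (4c) holds.*

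*Proof.* The set
$$\mathcal I=\{g\in C(X)^{**}:g\nu=0\text{ for all }\nu\in A^\perp\}$$
is a weak-star closed ideal of $C(X)^{**}$ contained in $A^{**}$. Thus $\mathcal I=eC(X)^{**}$ for a projection $e\in A^{**}$. We show that $\mathcal I=\ker\rho$.

For $\nu\in A^\perp$ let $\hat\nu(c)=\int(z-c)^{-1}d\nu(z)$. This integral converges absolutely for almost every $c$. At such a point, if $\hat\nu(c)\ne0$, then $c\in X$, and the measure $\nu/((z-c)\hat\nu(c))$ represents $c$ and has no atom there. So $c$ is not a peak point. By (4a), $\hat\nu=0$ almost everywhere off $G$.

For $g\in A^{**}$ we have $g\nu\in A^\perp$ and
$$\widehat{g\nu}=\rho(g)\hat\nu\quad\text{a.e. on }G.$$
This identity is clear for rational $g$ and extends by weak-star continuity. A measure is determined by its Cauchy transform, so $\ker\rho\subset\mathcal I$. Taking $\nu=dz$ on small circles in $G$ gives the reverse inclusion.

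Hence $\rho$ is injective on $(1-e)A^{**}$. Let $e_U$ be the preimage there of the indicator function of $U$. Injectivity shows that the $e_U$ are orthogonal projections with sum $1-e$. The map $\rho:e_UA^{**}\to H^\infty(U)$ is an algebra isomorphism. It is isometric, because both norms equal the spectral radius.

The convergence assertion follows from injectivity and weak-star compactness. Summing over $U$ shows that $\rho$ is onto, and Goldstine's theorem then gives (4c). ∎

### Completion of the proof

The implication (1)⇒(2) is trivial.

**(2)⇒(4) and (3)⇒(4).** Corollary 3.3 gives (4a). By Proposition 4.3, $K$ has rank at most $2$ on every component of $G$. Lemma 5.1 then gives (4b), and Lemmas 5.2 and 5.3 give (4c).

For the remaining implications assume (4), so that Lemma 5.3 applies. A component $U$ has no isolated boundary points, because $X$ is closed. So there is a conformal map $w$ of $U$ onto a disk or a nondegenerate round annulus $\mathbb A$. For a bounded holomorphic matrix function on $\mathbb A$, the Fejér means of its Taylor or Laurent series are rational and do not increase the norm. They converge on $\mathbb A$ and almost everywhere on $\partial\mathbb A$.

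**(4)⇒(1).** A contractive representation of $A$ extends to a weak-star continuous contractive representation of $A^{**}$. The images of $e$ and the $e_U$ are contractive idempotents, hence orthogonal projections, and they decompose the representation.

On the C\*-algebra $eC(X)^{**}$, the representation is a $*$-homomorphism. On $e_UA^{**}\cong H^\infty(\mathbb A)$, its restriction to $R(\overline{\mathbb A})$ is completely contractive by the theorem of Sz.-Nagy or of Agler. Fejér means and weak-star continuity extend this to all of $H^\infty(\mathbb A)$. So every summand is completely contractive.

**(4)⇒(3).** A peak point has only one representing measure. Let $x\in U$, and let $\omega$ be a representing measure for $x$ on $\partial X$. View the elements of $C(X)^{**}$ in $L^\infty(\omega)$. Then $e_U=1$ almost everywhere, and $w\in e_UA^{**}$ takes values in $\overline{\mathbb A}$.

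Let $Z:\mathbb A\to U$ be the inverse conformal map, with Fejér means $Z_j$. Then $Z_j(w)\to z$ weak-star in $L^\infty(\omega)$. On the set where $w\in\mathbb A$, this forces $z=Z(w)\in U$, so that set is $\omega$-null.

Therefore $w_*\omega$ is a representing measure for $w(x)$ on $\partial\mathbb A$. It is classical that these measures are absolutely continuous and form a point (for the disk) or a segment (for the annulus). It follows that $z=Z(w)$ almost everywhere, so $\omega=Z_*(w_*\omega)$. Thus the representing measures for $x$ lie in an affine image of a segment. They form a compact convex set, so (3) holds. ∎

## 6. Proof of Theorem C

We use matrix Herglotz representations, as in [5, 12], and the idea of a maximal dilation from the theory of Arveson's boundary representations.

Fix $a\in R$, and normalize the Poisson kernel to equal $1$ at $a$. Call a holomorphic function on $R$, scalar or operator valued, *admissible* if it satisfies the $q$ conditions defining $A$. These conditions define a unital subalgebra of a finite-dimensional algebra of jets. So admissibility is preserved by products and locally uniform limits, and by reciprocals of zero-free scalar functions.

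**Step 1: a scalar measure.** The Poisson integral of a real measure $\nu$ on $\partial R$ is the real part of an admissible function exactly when $\int h\,d\nu=0$, for a certain continuous map $h:\partial R\to\mathbb R^\beta$. The components of $h$ express the $b_1(R)$ period conditions and the real and imaginary parts of the $q$ constraints. The constraints are computed using a harmonic conjugate on a fixed simply connected region containing the relevant points. The components are linearly independent, since periods can be prescribed arbitrarily and the other $2q$ conditions are independent on $\operatorname{Re}A(R)$.

Let $0\ne\lambda\in\mathbb R^\beta$, and let $\omega_a$ be harmonic measure at $a$. Since $\int h\,d\omega_a=0$, the function $\lambda\cdot h$ changes sign. The measure $(\lambda\cdot h)\omega_a$ annihilates all functions in $A(R)$ that vanish to high order at the constraint points. By the F. and M. Riesz theorem for bordered surfaces, it is the boundary value of a nonzero meromorphic differential. So $\lambda\cdot h$ vanishes on no arc.

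We can therefore choose finitely many boundary points whose images under $h$ have $0$ in the interior of their convex hull. After a small perturbation, any $\beta$ of these images are linearly independent. Put $v=(1,h)$. By Carathéodory's theorem, there are points $x_0,\dots,x_\beta$ and weights $t_i>0$ such that the vectors $v(x_i)$ form a basis of $\mathbb R^{\beta+1}$ and
$$\sum_it_iv(x_i)=(1,0,\dots,0).$$

**Step 2: a matrix measure.** Let $N=k+1$. For $i=1$ and $i=2$, let $(E_{il})_{l=1}^N$ be the rank-one projections of the standard basis and of the Fourier basis of $\mathbb C^N$, respectively. Together they generate $M_N$. Choose distinct boundary points $x_{il}$ near $x_i$. For every other $i$, including $i=0$, use the single projection $I$ and the single point $x_i$. This is where we need $\beta\ge2$.

Put $V_i=\sum_lv(x_{il})\otimes E_{il}$, a $(\beta+1)$-tuple of Hermitian matrices. If the $x_{il}$ are close enough to the $x_i$, the implicit function theorem gives positive definite matrices $M_i$, close to $\sqrt{t_i}\,I$, with
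$$\sum_iM_iV_iM_i=(I,0,\dots,0).$$
The square block matrix with columns $M_iV_i$ is close to an invertible one. Hence, for operators $Z_i$ with values in $\mathbb C^N$,
$$\sum_iM_iV_iZ_i=0\quad\Longrightarrow\quad Z_0=\dots=Z_\beta=0.\tag{6.1}$$

The Poisson integral of $\nu=\sum_{i,l}M_iE_{il}M_i\,\delta_{x_{il}}$ is $\operatorname{Re}G$ for an admissible matrix function $G$ with $G(a)=I$. By reflection, $G$ is meromorphic across $\partial R$. At $x_0$ it has a simple pole with invertible residue. Therefore
$$F=(G-I)(G+I)^{-1}$$
belongs to $M_N(A)$ and satisfies $\|F\|\le1$, $F(a)=0$ and $F(x_0)=I$.

**Step 3: the contradiction.** Suppose every finite-dimensional $k$-contractive representation of $A$ is $N$-contractive. Apply Lemma 2.1 to $(1-1/j)F$ on increasing finite sets with dense union in $R$, and take a Hilbert space ultraproduct. This gives (2.1) on all of $R$, with a unitary operator matrix and an admissible contractive function $\Phi$ vanishing at $a$. In particular $\|\Phi(z)\|<1$ on $R$. By the Amitsur–Levitzki theorem, the $*$-algebra generated by the values of $\Phi$ satisfies the standard polynomial identity of degree $2k$.

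The operator $W=D+BC$ is unitary. The function $H=(I-D\Phi)^{-1}B$ satisfies $(I-W\Phi)H=B(I-F)$ and $B^*H=I$. Hence
$$\widetilde G=(I+W\Phi)(I-W\Phi)^{-1}$$
is admissible, has positive real part, and satisfies $\widetilde G(a)=I$ and $B^*\widetilde GB=G$. Let $\tilde\nu$ be the positive operator measure whose Poisson integral is $\operatorname{Re}\widetilde G$. Then
$$B^*\tilde\nu B=\nu,\qquad\int v\,d\tilde\nu=(I,0,\dots,0).$$

Put $\Pi=I-BB^*$. By positivity, the measure $B^*\tilde\nu\,\Pi$ is carried by the points $x_{il}$, and its mass at $x_{il}$ has range in $\operatorname{ran}(M_iE_{il})$. For fixed $i$ the $E_{il}$ are orthogonal, so these masses can be written as $M_iE_{il}Z_i$. Integrating $v$ gives $\sum_iM_iV_iZ_i=0$. By (6.1), $B^*\tilde\nu\,\Pi=0$.

Thus $B^*\widetilde G\,\Pi=-B^*\widetilde G^*\Pi$. One side is holomorphic, the other is antiholomorphic, and both vanish at $a$. So both are zero. It follows that $\operatorname{ran}B$ reduces every $W\Phi(z)$ and that $W\Phi(z)B=BF(z)$. Consequently
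$$\Phi(w)^*\Phi(z)B=BF(w)^*F(z).$$

The $*$-algebra generated by the matrices $F(w)^*F(z)$ therefore satisfies the standard identity of degree $2k$. Letting $w\to x_0$ shows that it contains every $F(z)$, and also $I$. It then contains every $G(z)$, and so every mass $M_iE_{il}M_i$. Summing over $l$ shows that it contains $M_i^2$, hence $M_i^{-1}$, hence every $E_{il}$. So it is the full algebra of $(k+1)\times(k+1)$ matrices, which satisfies no polynomial identity of degree $2k$. This contradiction proves Theorem C. ∎
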